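\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\VV}{\mathbb V}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{The tautological range of the Chow ring of $\M_{g,n}$ for $6\le g\le 9$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $6\le g\le 9$, we prove that the rational Chow ring $A^*(\M_{g,n})$ is tautological if and only if $2g+n\le 23$. We also prove that $A^*(\M_{8,8})$ is finitely generated, although it is not tautological.
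\end{abstract}

\section{Introduction}

The moduli space $\M_{g,n}$ of smooth pointed curves carries natural cycle classes, the $\psi$ and $\kappa$ classes. Its Chow ring is called \emph{tautological} if they generate it, and in that case it is finitely generated. Deciding for which $(g,n)$ this happens is a problem that goes back to Mumford; see \cite{La} for a survey.

The ring $A^*(\M_g)$ is tautological for $g\le 9$, the last cases being due to Penev and Vakil \cite{PV} and to Canning and Larson \cite{CL1}. With marked points, Canning and Larson \cite{CL2} reached $n\le 11$ in genus $3$ and $4$, $n\le 7$ in genus $5$, and $n\le 5$ in genus $6$. Canning, Larson and Payne \cite{CLP} reached $n\le 3$ in genus $7$. Liu treated $\M_{5,8}$ and $\M_{5,9}$ in \cite{L1}, proved that $A^*(\M_{5,10})$ is finitely generated in \cite{L2}, and proved that it is tautological in \cite{L3}. In the other direction, Faro and Tamborini \cite{FT}, extending van Zelm \cite{vZ}, found non-tautological classes whenever $2\le g\le 12$ and $2g+n\ge 24$. We close the gap between these results in four genera.

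\begin{theorem}\label{main}
Let $6\le g\le 9$. The Chow ring of $\M_{g,n}$ is tautological if and only if $2g+n\le 23$.
\end{theorem}

\begin{center}
\begin{tabular}{lcccc}
\toprule
genus & $6$ & $7$ & $8$ & $9$\\
\midrule
range in the works above & $n\le5$ & $n\le3$ & $n=0$ & $n=0$\\
exact range & $n\le11$ & $n\le9$ & $n\le7$ & $n\le5$\\
\bottomrule
\end{tabular}
\end{center}

\begin{cor}\label{cor}
If $6\le g\le9$ and $2g+n\le23$, then the pure cohomology $\bigoplus_kW_kH^k(\M_{g,n},\QQ)$ is tautological.
\end{cor}

Finite generation persists beyond this range. To our knowledge, the following is the first case in which it is established for a non-tautological $A^*(\M_{g,n})$.

\begin{theorem}\label{eight}
The Chow ring of $\M_{8,8}$ is finitely generated as a $\QQ$-algebra, and it is not tautological.
\end{theorem}

\textbf{Proof technique and outline of the paper.}
As in \cite{CL2}, we stratify $\M_g$ so that the curves of each stratum have explicit equations. Where the marked points impose independent conditions on the equations, generators of the Chow ring can be read off. The difficulty is the dependent locus, which Liu \cite{L2,L3} handles for $\M_{5,10}$ by a classification into fifteen configurations. Our main tools avoid such classifications. Lemma \ref{det} disposes of every locus on which some marked points form a divisor in a given linear system. Lemma \ref{dual} shows that, if the points fail by at most $r$ to be independent, then all cycles come from varieties defined by only $r$ of the equations.

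Section \ref{prelim} contains preliminaries. In Section \ref{plane} we treat curves with a plane model of low degree. In Section \ref{biell} we treat bielliptic curves. For $(g,n)=(6,10)$ this locus receives the infinite-dimensional Chow group of $\M_{1,11}$, and we show that these classes contribute nothing new. Section \ref{tetra} concerns one tetragonal stratum, and Section \ref{mukai} concerns Mukai's models. The theorems are proved in Section \ref{proofs}. We do not treat $g\le5$ or $g\ge10$.

\textbf{Notation.} Chow groups have rational coefficients. For $B\to\M_g$, we write $\C^n_B$ for the $n$-th fiber power of the universal curve over $B$, and $B_n\subset\C^n_B$ for the complement of the diagonals $\Delta_{ij}$. We put $D=p_1+\dots+p_n$.

\textbf{Convention.} Projective spaces parametrize lines. We do not distinguish a stack from a gerbe over it with finite band, since they have the same rational Chow groups.

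\textbf{Characteristic hypothesis.} We work over $\mathbb C$.

\section{Preliminaries}\label{prelim}

For $U\subset\M_g$ open, let $R^*(\C^n_U)$ be the ring generated by the $\kappa$ classes, the $\psi_i$ and the $\Delta_{ij}$, and let $R^*(U_n)$ be its restriction. These rings are preserved by pullback and pushforward along projections and diagonals. Hence, if $A^*(\M_{g,m})$ is tautological for all $m\le n$, so is $A^*(\C^n_U)$. We use the following known results.

\begin{prop}\label{known}
\begin{enumerate}
\item $A^*(\M_g)$ is tautological for $6\le g\le9$ \cite{PV,CL1}.
\item For $g\ge6$ and $n\le g+7$, every class on $\M_{g,n}$ supported on hyperelliptic or trigonal curves is tautological \cite{CL2}.
\item The class of the bielliptic locus in $\M_g$ is tautological for $6\le g\le11$ \cite{PV,CL1,CL3}.
\item $A^*(\M_{1,k})=\QQ$ for $k\le10$ \cite{B}.
\end{enumerate}
\end{prop}

\begin{defn}
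A class on $U_n$ is \emph{negligible} if it lies in $R^*(U_n)+R^{>0}(U_n)\cdot A^*(U_n)$.
\end{defn}

If every class is negligible, then every class is tautological, by induction on the degree. Negligible classes extend from open substacks to negligible classes. By excision, it is therefore enough to remove closed strata from $\M_g$ one after another, and to check each time that the classes supported over the stratum are negligible.

\medskip\noindent
\textbf{Standing assumption.} We fix $6\le g\le9$ and $n\ge1$, and assume by induction that $A^*(\C^m_{\M_g})$ is tautological for all $m<n$.

\begin{lemma}\label{det}
Let $B\to\M_g$ be a morphism, $N$ a line bundle on $\C_B$, and $J\subset\{1,\dots,n\}$ a subset containing $n$. Let $Z\subset\C^n_B$ be the reduced closed locus where $\OO_C(\sum_{i\in J}p_i)\cong N|_C$, and let $\pi$ forget $p_n$. Then every class supported on $Z$ has the form
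\[
\Bigl(p_n^*c_1(N)-\sum_{i\in J\setminus\{n\}}\Delta_{in}\Bigr)\cdot\pi^*a+\pi^*b,\qquad a,b\in A_*(\C^{n-1}_B).
\]
\end{lemma}

\begin{proof}
The map $Z\times_B\C_B\to\C^n_B$ given by $(z,x)\mapsto(\pi(z),x)$ is the base change of $\pi|_Z$ along $\pi$. It sends the divisor $\{x=p_n\}$ isomorphically to $Z$. By the seesaw theorem this divisor has class $x^*c_1(N)-\sum_{i\in J\setminus\{n\}}[x=p_i]+\delta$, where $\delta$ is the class of a line bundle on $Z$. For $\gamma\in A_*(Z)$, take $a=\pi_*\gamma$ and $b=\pi_*(\delta\gamma)$.
\end{proof}

In particular, classes supported where some of the marked points form a canonical divisor are tautological.

The next lemma is the usual spreading-out argument. We say that some classes generate a Chow ring \emph{universally} if they do so over every algebraically closed extension of the ground field.

\begin{lemma}\label{spread}
Let $X\to B$ be a smooth representable morphism of quotient stacks of finite type.
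\begin{enumerate}
\item Let $T_\alpha\to B$ be proper and representable, with a collection of vector bundles on each $X_{T_\alpha}$. Suppose that every geometric point $b$ of $B$ lifts to some $T_\alpha$ in such a way that the Chern classes of these bundles generate $A^*(X_b)$ universally. Then $A_*(X^n_B)$ is spanned by pushforwards from the $X^n_{T_\alpha}$ of classes $P\cdot\gamma$, where $\gamma$ is pulled back from $T_\alpha$ and $P$ is a polynomial in these Chern classes on the $n$ factors.
\item If each $A^*(X_b)$ is universally spanned by fewer than $n$ classes, then $A_*(X^n_B)$ has no nonzero class that is alternating under $S_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By equivariant approximation we may assume that $B$ is an algebraic space. Suppose first that the polynomials $P$ span each $A^*(X_b^n)$. Let $Z\subset X^n_B$ be a subvariety, $B'$ the closure of its image, and $b$ the geometric generic point of $B'$. The lift of $b$, and a rational equivalence between $Z_b$ and some $P$, are defined over a finite extension of the function field of $B'$. Spreading out and pushing forward writes $[Z]$ as a class of the required form plus a class supported over a proper closed subset of $B'$. We conclude by induction on $\dim B'$.

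This proves (1) for $n=1$. Applying that case to the projections $X_b\times Y\to Y$ shows that $A^*(X_b)^{\otimes n}\to A^*(X_b^n)$ is onto, and (1) follows. In (2), the same surjection shows that the alternating projector kills $A^*(X_b^n)$. It therefore lowers the dimension of the support in $B$. Being idempotent, it is zero.
\end{proof}

\section{Curves with a plane model}\label{plane}

Fix $d$ and $\mathbf m=(m_1\ge\dots\ge m_k\ge2)$ with $g=\binom{d-1}2-\sum\binom{m_j}2$, and put
\[
e=3d-\sum m_j.
\]
A birational plane model has \emph{type} $(d;\mathbf m)$ if it has degree $d$ and its singular points, including infinitely near ones, have multiplicities $\mathbf m$.

\begin{defn}\label{adm}
The type $(d;\mathbf m)$ is \emph{admissible} on an open $U\subset\M_g$ if $e>0$ and the curves of $U$ satisfy the following conditions.
\begin{enumerate}
\item Every $g^2_d$ is base point free.
\item The map given by a $g^2_d$ is birational onto its image whenever one of its fibers contains a divisor of degree $m_1$ (always, if $k=0$).
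\item No birational plane model of degree $d$ has a multiplicity sequence lexicographically larger than $\mathbf m$.
\end{enumerate}
\end{defn}

Fix an admissible type. Let $\mathcal P$ be the stack, over $B\mathrm{SL}_3$, of towers $S=S_k\to\dots\to S_0=\PP^2$, where $S_j$ is the blowup of $S_{j-1}$ at a point $z_j$. Let $\mathcal S\to\mathcal P$ be the universal surface, $H$ the hyperplane class, and $E_j$ the total exceptional divisors. By the projective bundle and blowup formulas, the Chow ring of the fiber power $\mathcal S^n$ is generated by $A^*(B\mathrm{SL}_3)$ and by the classes $H,E_j$ evaluated at the $z_i$ and at the $n$ points.

Let $\W$ parametrize such towers together with a smooth connected curve $C\in|dH-\sum m_jE_j|$ belonging to $U$. The bundle $M=\omega_S^{-1}|_C$ has degree $e>0$, so
\[
H^1(S,\OO(C))=H^1(C,\omega_C\otimes M)=0,\qquad H^2(S,\OO(C))=0.
\]
Thus $\W$ is open in a projective bundle over an open substack of $\mathcal P$. If nonempty, it is smooth of dimension $3d+g-9-\sum(m_j-2)$. Let $\zeta$ be the hyperplane class of this bundle. Let $\Lambda_n\subset A^*(\C^n_\W)$ be the subring generated by $\zeta$, $A^*(\mathcal S^n)$ and $R^*(\C^n_U)$.

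\begin{lemma}\label{push}
The map $\W\to U$ is proper, and its image consists of the curves with a model of type $(d;\mathbf m)$. The pushforward of $\Lambda_n$ lies in $R^*(\C^n_U)$.
\end{lemma}

\begin{proof}
We build $\W$ in steps. The stack of $g^2_d$'s on curves of $U$ is proper over $U$, and by (1) it carries a map $f_0:C\to S_0$. Given $f_{j-1}:C\to S_{j-1}$, choose $z_j\in S_{j-1}$ and an effective divisor $T_j\subset f_{j-1}^{-1}(z_j)$ of degree $m_j$. These choices form a proper stack over the previous one. By (2) and (3), we have $T_j=f_{j-1}^{-1}(z_j)$ on geometric fibers, and hence in families by Nakayama's lemma. So $f_{j-1}$ lifts to $f_j:C\to S_j$, with $f_j^*E_j=T_j$. The last map $f_k$ is birational onto a curve of arithmetic genus $g$, so it is an embedding. The last stack is therefore $\W$. Every model of type $(d;\mathbf m)$ occurs, by blowing up in order of decreasing multiplicity.

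Let $\widetilde\W\to\W$ parametrize a line in $S_0$, an ordering of its preimage $T_0\subset C$, and orderings of $T_1,\dots,T_k$. This is a finite flat cover of a $\PP^2$-bundle. Put $N=d+\sum m_j$, and let $\mathbb G\to\C^N_U$ be the Grassmann bundle of planes $\mathcal K\subset H^0(\OO_{T_0}(T_0))$. Call a class on $\mathbb G$ tautological if it is a polynomial in $R^*(\C^N_U)$ and the $c_i(\mathcal K)$.

We cut out $\widetilde\W$ in $\mathbb G$ by successive sections of vector bundles. First impose the vanishing of $\mathcal K\to H^1(\OO_C)$, which is $2g$ equations. This gives a net in $|T_0|$ containing $T_0$. Next let $y_j$ be the first point of $T_j$ and put $z_j=f_{j-1}(y_j)$. Since $\OO(-H)$ has no cohomology on $S_{j-1}$, the Serre construction gives, in families, a rank $2$ bundle $F_j$ on $S_{j-1}$ with a section whose zero scheme is $z_j$. The condition $T_j\subset f_{j-1}^{-1}(z_j)$ is the vanishing of the induced section of
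\[
H^0\bigl(f_{j-1}^*F_j(-y_j)|_{T_j-y_j}\bigr),
\]
a bundle of rank $2(m_j-1)$.

At every stage the net is an extension of $\mathcal K$ by $\OO$, its line bundle is $\OO(T_0)$, and $E_i$ pulls back to $T_i$. Hence all classes from fiber powers of the surfaces, including $c_i(F_j)$, pull back to restrictions of tautological classes. The top Chern classes of the bundles above are therefore such restrictions. So is the hyperplane class $h$ of the $\PP^2$-bundle, and so is $\zeta$, by adjunction at a point of $T_0$. Finally,
\[
\dim\mathbb G-2g-\sum2(m_j-1)=3d+g-7-\sum(m_j-2)=\dim\widetilde\W.
\]
So $\widetilde\W$ is locally a complete intersection of these equations, and its class in $\mathbb G$ is tautological.

For $\lambda\in\Lambda_n$, it follows that $h^2\lambda$ pushes forward from $\C^n_{\widetilde\W}$ to a tautological class on $\C^n_{\mathbb G}$, and then to one on $\C^n_U$. The result is a nonzero multiple of the pushforward of $\lambda$.
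\end{proof}

The dependent locus is governed by the line bundle
\[
P=\omega_C\otimes M^{-1}=\OO_C\Bigl((d-6)H-\sum(m_j-2)E_j\Bigr).
\]

\begin{prop}\label{planeprop}
Suppose that one of the following holds:
\begin{enumerate}
\item $n\le e$;
\item $n=e+1$ and $P$ is base point free on every curve of $\W$;
\item $n=e+2$ and the type is $(7;2,\dots,2)$ or $(8;3,2,\dots,2)$.
\end{enumerate}
Then $A^*(\C^n_\W)=\Lambda_n$. Consequently every class on $U_n$ supported on curves with a model of type $(d;\mathbf m)$ is tautological.
\end{prop}

\begin{proof}
In case (3), $P$ is $H$ or $2H-E_1$, the pullback of a very ample bundle on $S_0$ or $S_1$. Thus the hypothesis passes from $n$ to $n-1$. We use induction, the case $n=0$ being clear. Classes supported on diagonals lie in $\Lambda_n$, so we may assume that the points are distinct.

The group $H^1(S,I_D(C))$ equals $H^1(C,\omega_C\otimes M(-D))$, which is dual to $H^0(C,M^{-1}(D))$. The locus where it vanishes is open in a projective bundle over an open substack of $\mathcal S^n$. Its Chow ring is therefore generated by $\Lambda_n$.

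On the remaining locus, $D\in|M+T|$ for an effective divisor $T$ of degree $n-e\le2$. If $T$ imposes independent conditions on $|P|$, Riemann--Roch gives $|M+T|=|M|+T$. Then $e$ of the marked points form a divisor in $|M|$. Otherwise we are in case (3), and $T$ is contracted to a point of $S_0$ or $S_1$, respectively. This point has multiplicity $2$, so $T=T_j$ for some $j$, and $D\in|M(E_j)|$.

The dependent locus is thus covered by finitely many loci as in Lemma \ref{det}, with $N$ restricted from $\mathcal S$. By that lemma and induction, the classes supported there lie in $\Lambda_n$. The last assertion follows from Lemma \ref{push}, since proper surjections induce surjections on Chow groups.
\end{proof}

\section{The bielliptic locus}\label{biell}

In this section, $U$ is the locus of curves that are not hyperelliptic, trigonal or plane quintics.

\begin{prop}\label{biellprop}
If $2g+n\le23$, every class on $U_n$ supported on bielliptic curves is negligible.
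\end{prop}

Let $\mathcal B_g^m\subset\M_{g,2m}$ be the irreducible locus where a bielliptic involution exchanges $p_{2i-1}$ and $p_{2i}$ for all $i$.

\begin{lemma}\label{pairs}
For $h\ge6$ and $h+m\le11$, the class $[\mathcal B_h^m]$ is negligible.
\end{lemma}

\begin{proof}
We use induction on $m$, starting from Proposition \ref{known}(3). Add to $\M_{h+1,2m-2}$ the divisor of irreducible curves with one node, and let $\xi$ be the gluing map from $\M_{h,2m}$. By induction and excision, the closure of $\mathcal B_{h+1}^{m-1}$ has class $\sum\tau_i\gamma_i+\xi_*\delta$, where the $\tau_i$ are monomials of positive degree in $\psi$ and $\kappa$ classes. Its pullback by $\xi$ is negligible, because $\xi^*\xi_*\delta$ is divisible by $\psi_{2m-1}+\psi_{2m}$.

On a nodal curve in the closure, the limiting involution either exchanges the two branches or preserves them. The first case gives exactly $\mathcal B_h^m$. In the second case the normalization is hyperelliptic. So the pullback is a positive multiple of $[\mathcal B_h^m]$ plus a class covered by Proposition \ref{known}(2).
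\end{proof}

A bielliptic cover $C\to E$ has the form $y^2=s$ in the total space of a line bundle $\eta$ of degree $g-1$ on $E$. Let $\mathcal B$ parametrize such covers with a point $o\in E$ satisfying $\eta\cong\OO((g-1)o)$. It is finite over the bielliptic locus. Let $\E\to\M_{1,1}$ be the universal curve. The images $q_i$ of the marked points define a map $\mathcal B_n\to\E^n$.

\begin{lemma}\label{ell}
On the open substack of $\mathcal B_n$ where $h^0(D-K_C)=0$, every class is pulled back from $\E^n$. The divisor $\{q_i=o\}$ pulls back to $\psi_i/(g-1)$.
\end{lemma}

\begin{proof}
Allow the equations $y^2+ay+s=0$. By completing the square, this replaces $\mathcal B$ by an affine bundle over it. The points impose affine linear conditions on
\[
(a,s)\in H^0(\eta)\oplus H^0(\eta^2)\cong H^0(\omega_C^2),
\]
and these are independent exactly when $h^0(D-K_C)=0$. This locus is therefore obtained from $\E^n\times B\mathbb G_m$ by passing to affine bundles and open substacks. The discriminant of $a^2-4s$ trivializes a line bundle of nonzero $\mathbb G_m$-weight. Since $A^1(\M_{1,1})=0$, the generator of $A^*(B\mathbb G_m)$ pulls back to zero. The last assertion holds because $\omega_C$ is the pullback of $\eta\otimes\omega_E$.
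\end{proof}

\begin{proof}[Proof of Proposition \ref{biellprop} for $n\le9$]
Stratify $\E^n$ by the coincidences among $o,q_1,\dots,q_n$. By Proposition \ref{known}(4), the closures of the strata span $A^*(\E^n)$. As $n<2g-2$, their pullbacks span $A^*(\mathcal B_n)$. If some $q_i=o$ on the stratum, the pullback is divisible by $\psi_i$. If three $q_i$ coincide, it is zero. Otherwise it pushes forward to a multiple of a pullback of $[\mathcal B_g^m]$ with $2m\le n$, and Lemma \ref{pairs} applies.
\end{proof}

There remain $g=6$ and $n=10,11$. Here $h^0(D-K_C)>0$ only if ten marked points form a canonical divisor, and Lemma \ref{det} disposes of that locus.

The relative motive of $\E$ is $\mathbf 1\oplus h^1\oplus\mathbb L$, and the part of $h^1\otimes h^1$ invariant under exchanging the factors is $\mathbb L$ (see \cite{DM}). Hence $A^*(\E^n)$ is spanned by products of an alternating class from $(h^1)^{\otimes k}$, on $k$ of the factors, with classes of stratum closures on the other factors. For $k\le9$ these are combinations of classes of stratum closures, which are treated as above. For $k=11$ they vanish, because the automorphism $-1$ acts trivially on the Chow groups of the stack $\E^{11}$. For $k=10$ and $n=11$, we obtain pullbacks from $U_{10}$, possibly multiplied by a $\psi$ class. The following lemma therefore completes the proof of Proposition \ref{biellprop}.

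\begin{lemma}\label{ten}
Let $g=6$, and let $\beta\in A^*(\E^{10})$ be alternating. Pulling $\beta$ back to $\mathcal B_{10}$ and pushing forward gives a negligible class on $U_{10}$.
\end{lemma}

\begin{proof}
The locus in $\mathcal B_{10}$ where two given points are conjugate is open in $\mathcal B_9$. By the description of $A^*(\mathcal B_9)$ and Lemma \ref{pairs}, classes supported there are negligible. We delete the images of these loci from $U_{10}$.

Let $\mathfrak S$ be the reduced stack of quintic surfaces in $\PP^5$, modulo $\mathrm{PGL}_6$, that are either del Pezzo surfaces with at worst du Val singularities or cones over smooth elliptic normal curves. It is irreducible, since the cones are limits of del Pezzo surfaces. Each canonical curve of $U$ is a quadric section of exactly one such surface, which is a cone precisely when the curve is bielliptic \cite{S,M1}. The pairs $(S,C)$ form an open substack of a projective bundle over $\mathfrak S$, and by Zariski's main theorem this substack is $U$. So $U\to\mathfrak S$ is smooth and surjective, $\mathfrak S$ is smooth, and the cones form a smooth substack $\mathfrak S_0$ of codimension $5$.

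Let $\mathcal Y\to\mathfrak S$ parametrize ten smooth points of $S$, no two of them on one ruling if $S$ is a cone. Let $i:\mathcal Y_0\to\mathcal Y$ be the part over $\mathfrak S_0$. Let $\mathcal X$ be the stack of genus one curves with a divisor class $\eta$ of degree $5$ and ten distinct points $q_j$. Then $\mathcal Y_0$ is the rank $5$ vector bundle
\[
\Bigl(\bigoplus_{j=1}^{10}\eta_{q_j}\Bigr)\big/H^0(\eta)
\]
over $\mathcal X\times B\mathbb G_m$, where $\mathbb G_m$ scales the cone. Thus $A^*(\mathcal Y_0)=A^*(\mathcal X)[t]$. After summing over the choices of $o$, we may regard $\beta$ as an alternating class on $\mathcal X$. We must show that $i_*\beta$ pulls back to a negligible class.

Let $Z\subset\mathcal Y$ be the closed locus where the ten points lie in a hyperplane. On a cone, such a hyperplane is unique and misses the vertex, because the $q_j$ are distinct. Near $\mathcal Y_0$, the stack $Z$ therefore parametrizes a surface, a smooth hyperplane section, and ten points on that section. There it is smooth over $\mathfrak S$ and maps to $\mathcal X$. The intersection $Z\cap\mathcal Y_0$ is transverse and is the zero section of the bundle above.

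Pull $\beta$ back to this open part of $Z$, extend it to $Z$, push it forward to $\mathcal Y$, and take the alternating part. We obtain a class $\alpha$ supported on $Z$ with
\[
i^*\alpha=(t^5+\text{lower powers of }t)\,\beta.
\]
The Chow ring of the smooth locus of a quintic del Pezzo surface is universally spanned by at most seven classes. By Lemma \ref{spread}(2), $\alpha$ vanishes away from $\mathcal Y_0$. So $\alpha=i_*\alpha'$ for some $\alpha'$.

The surfaces fixed by the scaling group $\mathbb G_m$ are cones. Hence its weights on the normal bundle of $\mathfrak S_0$ are nonzero, and
\[
i^*\alpha=(ct^5+\text{lower powers of }t)\,\alpha',\qquad c\ne0.
\]
Comparing highest powers of $t$ gives $c\alpha'=\beta$. Therefore $i_*\beta=c\alpha$ is supported on $Z$. Its pullback is supported where $D$ is a canonical divisor, so it is tautological by Lemma \ref{det}.
\end{proof}

\section{Tetragonal curves of genus $9$}\label{tetra}

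Here the independence argument of \cite{CL2} suffices.

\begin{prop}\label{tetraprop}
Let $U\subset\M_9$ be the locus of curves with no $g^2_7$, and let $n\le5$. Every class on $U_n$ supported on tetragonal curves is tautological.
\end{prop}

\begin{proof}
The stack $\mathcal H$ of pairs $(C,A)$, with $C\in U$ and $A$ a $g^1_4$, is proper over $U$. Each $A$ defines a cover $f:C\to\PP^1$ of degree $4$. Write $f_*\omega_C=\OO(-2)\oplus\mathcal V$, where $\mathcal V$ has rank $3$ and degree $6$. By \cite{S,CE}, the curve is cut out in $\PP\mathcal V^\vee$ by two relative quadrics $Q_1,Q_2$, spanning the kernel in
\begin{equation}\label{ce}
0\to\mathcal F=\OO(b_1)\oplus\OO(b_2)\to\Sym^2\mathcal V\to f_*\omega_C^2\to0,\qquad b_1\ge b_2,\quad b_1+b_2=4.
\end{equation}
All summands of $\mathcal V$ have positive degree, since otherwise $h^0(2A)\ge4$ and $C$ has a $g^2_7$.

We claim that $b_1=b_2=2$. Suppose $b_1\ge3$. The space $\Hom(\mathcal V,\OO(2))$ has dimension at least $3$, and $Q_1$ imposes at most two homogeneous equations on it. So $Q_1$ vanishes on the section given by some quotient $\mathcal V\to\OO(s)$ with $s\in\{1,2\}$. This section meets $C$ in a divisor of degree $2s-b_2$, which imposes at most $s$ conditions on $|K_C-A|$. Adding part of that divisor to $A$ gives a $g^2_7$ or a $g^2_6$, unless $s=b_2=1$.

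For $b_2=1$ we have $H^1(\Sym^2\mathcal V(-b_i))=0$. So $C$ is a limit of covers with the same $b_i$ and with $\mathcal V=\OO(2)^3$. These have $s=2$, and again $C$ has a $g^2_7$. This proves the claim.

By \eqref{ce}, the quadrics now restrict onto $H^0(2K_C-2A)$. This bundle has degree $24$, so the marked points impose independent conditions. Also $H^1(\mathcal F^\vee\otimes\Sym^2\mathcal V)=0$. Hence $\mathcal H_n$ is open in a vector bundle over an open substack of the $n$-th fiber power of $\PP\mathcal V^\vee$, taken over the stack of pairs of bundles on $\PP^1$-bundles used in \cite{CL4}. The Chow ring of that stack is generated by $A^*(B\mathrm{SL}_2)$ and the K\"unneth components of the Chern classes of $\mathcal V$ and $\mathcal F$ \cite{CL4}. These classes, the $\psi_i$ and the $p_i^*c_1(A)$ therefore generate $A^*(\mathcal H_n)$.

As in Lemma \ref{push}, choose an ordered fiber $T_0$ of $f$. The resulting stack is cut out in $\PP H^0(\OO_{T_0}(T_0))$, over $\C^4_U$, by the vanishing of the map to $H^1(\OO_C)$. It has the expected dimension $2g+4$. By \eqref{ce} and Grothendieck--Riemann--Roch, all the generators are restrictions of polynomials in tautological classes and the hyperplane class of this projective bundle. The pushforward argument of Lemma \ref{push} applies.
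\end{proof}

\section{Linear sections of Mukai varieties}\label{mukai}

For $g=7,8,9$, let $U$ be the locus of curves with no $g^1_4$, no $g^2_7$, and no $g^1_5$, respectively. Let $X\subset\PP\VV$ be the spinor tenfold, $G(2,6)$, and $LG(3,6)$, respectively, with group $G=\mathrm{Spin}_{10},\mathrm{SL}_6,\mathrm{Sp}_6$. For $\xi\subset\VV^\vee$, write $X_\xi$ for the linear section defined by $\xi$, and $X^\circ_\xi$ for its transverse locus.

By Mukai \cite{M1,M2,M3}, the curves of $U$ are exactly the transverse curve sections $X_\Xi$. They are canonically embedded, and each isomorphism between two of them is induced by a unique automorphism of $X$. Thus $U$ is open in $[G(c,\VV^\vee)/G]$, where $c=\dim X-1$.

\begin{lemma}\label{ambient}
Every class on $[X^n/G]$ pulls back to a tautological class on $U_n$. The Chow ring of the locus in $U_n$ where the points are linearly independent is generated by tautological classes.
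\end{lemma}

\begin{proof}
Let $s_j$ be the power sums of the Chern roots of the dual universal subbundle on $X$. Then $A^*(X)$ is generated by $s_1$ and $s_j$, where $j=3,2,3$ in the three cases. Modulo products, $j!\ch_j(T_X)$ equals $s_3$, $2s_2$, $7s_3$, respectively. So $A^*([X^n/G])$ is generated over $A^*(BG)$ by $c_1(\OO(1))$ and $\ch_j(T_X)$ on each factor.

On the universal curve, $\OO(1)$ and $\omega$ differ by a line bundle from $U$, and $T_X$ is an extension of $\Xi^\vee(1)$ by $\omega^{-1}$. The first assertion now follows from Proposition \ref{known}(1). The independent locus is open in a Grassmann bundle over an open substack of $[X^n/G]$, with universal subbundle $\Xi$. This gives the second.
\end{proof}

The points of $D$ satisfy exactly $h^0(D)-1$ independent linear relations. In genus $9$, any five points of a curve in $U$ are independent, which gives the first of our three cases.

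\begin{prop}\label{g9}
For $g=9$ and $n\le5$, the ring $A^*(U_n)$ is tautological.
\end{prop}

\subsection{Genus $8$}

\begin{prop}\label{g8}
For $g=8$ and $n\le7$, the ring $A^*(U_n)$ is tautological.
\end{prop}

\begin{proof}
Since $C$ has no $g^2_7$, the points satisfy at most one linear relation. Let $\Sigma_J$ be the locus where there is a relation with support $J$, and put $d=|J|$ and $D_J=\sum_{i\in J}p_i$. Regard $p_i$ as a plane $E_i\subset V=\mathbb C^6$, and let $r=\dim\sum_{i\in J}E_i$.

The span $\PP^{d-2}$ of $D_J$ meets $G(2,r)$ in a finite set, as this set lies in $C$. So $d-2$ is at most the codimension of $G(2,r)$ in its Pl\"ucker space, which is $0,1,3$ for $r=3,4,5$. Also $d\ge4$, since $C$ is cut out by quadrics. The relation has the form $\sum\theta_i=0$ with $0\ne\theta_i\in\wedge^2E_i$. The $\theta_i$ define a symplectic form on $\bigoplus_JE_i^\vee$, and the relation says that the image $I$ of $V^\vee$ is isotropic. Hence $r=\dim I\le d$. The only possibilities are $(d,r)=(5,5),(6,6),(7,6)$.

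The data $(V,E_i,[\theta_i],I,V^\vee\twoheadrightarrow I)$, with the $\theta_i$ taken up to a common scalar, form an open substack of a vector bundle over an isotropic Grassmann bundle. Adding the other marked points and $\Xi$ involves only Grassmann bundles and open conditions. So $\Sigma_J$ is irreducible, and by Lemma \ref{ambient} its Chow ring is generated by tautological classes and the $c_i(I)$. For $d=6,7$ we have $I=V^\vee$.

For $d=5$, let $L=\ker(V^\vee\to I)$, and let $E$ be the universal subbundle on $C$. The section of $E^\vee$ given by $L$ vanishes exactly on $D_J$. Indeed, a larger zero scheme would span a $\PP^4$ meeting $G(2,5)$ in a finite set. We obtain
\[
0\to L\otimes\OO(D_J)\to E^\vee\to L^{-1}\otimes\det E^\vee(-D_J)\to0.
\]
The outer terms have $2$ and $4$ sections, so $V^\vee=H^0(E^\vee)$ is an extension of their spaces of sections. The bundle $H^0(\OO(D_J))/\OO$ is the tangent line at any point of $D_J$. Thus $H^0(\OO(D_J))$ has tautological first Chern class, and by Riemann--Roch so does $H^0(\omega(-D_J))$. Taking determinants shows that $(2-4)c_1(L)$ is tautological. Hence the $c_i(I)$ are tautological in this case too.

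Remove the $\Sigma_J$ in order of increasing $d$. At its turn, $\Sigma_J$ is the locus $h^0(D_J)\ge2$. It has the expected codimension $9-d$, since pencils of degree $d$ depend on $2g+2d-5$ parameters. Its class is therefore tautological by the Porteous formula, and so is every class supported on it. Lemma \ref{ambient} covers what remains.
\end{proof}

\subsection{Sections of small codimension}

Let $\mathcal G_j\subset[G(j,\VV^\vee)/G]$ be the open substack of those $\xi$ contained in some $\Xi\in U$. Let $\mathcal X_j\to\mathcal G_j$ be the smooth family with fibers $X^\circ_\xi$. The Grassmann bundle $\mathcal F_j$ of subspaces $\xi\subset\Xi$ gives a correspondence of smooth stacks
\[
\mathcal X_j^n\xleftarrow{\ \rho\ }\mathcal F_j\xrightarrow{\ \pi\ }U_n.
\]
The next lemma is a generation statement in the spirit of Jiang's formula for Quot schemes \cite{J}. It requires no hypothesis on the dimensions of the degeneracy loci.

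\begin{lemma}\label{dual}
Suppose that $h^0(D)\le r+1$ on $U_n$, with $r\le c$. Then $A^*(U_n)$ is generated as an $A^*(U)$-module by the groups $\pi_*\rho^*A^*(\mathcal X_j^n)$ for $0\le j\le r$.
\end{lemma}

\begin{proof}
On $[X^n/G]$, consider the evaluation map $\phi:\VV^\vee\to F=\bigoplus\OO(1)_{p_i}$. Let $O_j$ be the reduced locus where its cokernel has rank $j$. The part of $U_n$ over $O_j$ is open in the Grassmann bundle $G(c,\ker\phi)$. Its Chow group is therefore generated over $A^*(U)$ by pullbacks of cycles $\gamma$ on $O_j$. By descending induction on $j$, we may delete the loci of larger corank. Let $\widetilde\gamma$ be the preimage of $\gamma$ in $\mathcal X^n_j$.

The map $\rho$ factors as an embedding followed by a smooth map: choose any $\Xi\supset\xi$ in $U$, then impose the vanishing of a section of $\Hom(\Xi/\xi,F)$. Over $O_j$, this is a transverse section of the subbundle $\Hom(\Xi/\xi,\operatorname{im}\phi)$. By the excess intersection formula, $\rho^*\widetilde\gamma$ is the preimage of $\gamma$ multiplied by
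\[
c_{j(c-j)}\bigl((\Xi/\xi)^\vee\otimes\operatorname{coker}\phi\bigr).
\]
This class has degree $\pm1$ on the fibers $G(j,c)$ of $\pi$. So $\pi_*\rho^*\widetilde\gamma$ is the pullback of $\gamma$, up to sign.
\end{proof}

\subsection{Genus $7$}

We recall some geometry of the spinor tenfold; see \cite{M2,K}. The variety $X$ and its dual $X^\vee\subset\PP\VV^\vee$ parametrize the two families of maximal isotropic subspaces $U_p,U_w\subset\mathbb C^{10}$. Both are cut out by quadrics, and $G$ has two orbits on $\PP\VV^\vee$.

\begin{itemize}
\item For $w\in X^\vee$, the hyperplane section $X_w$ is the locus where $U_p\cap U_w\ne0$. Its smooth locus $X_w^\circ$ is where $E=U_p\cap U_w$ has dimension $2$. This is an affine bundle over $G(2,U_w)$, and $\det E^\vee=\OO(1)$ on it.
\item An isotropic line $R$ defines a six-dimensional quadric $Q=\{p:R\subset U_p\}$, the intersection of $X$ with a $\PP^7$. Projection from this $\PP^7$ makes $X\setminus Q$ an affine bundle over a smooth quadric $Q'\subset\PP^7$. The hyperplanes containing $Q$ meet $X^\vee$ in the dual quadric $\{w:R\subset U_w\}$. Every conic of $X^\vee$ whose plane is not in $X^\vee$ lies in such a quadric, for a unique $R$.
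\item The lines of $X^\vee$ are the loci $\{w:R_3\subset U_w\}$, with $R_3$ isotropic of dimension $3$.
\end{itemize}

By the second item, a smooth hyperplane section of $X$ is the union of $Q$ and an affine bundle over a smooth five-dimensional quadric. Its Chow ring thus equals its cohomology, and by the Lefschetz theorems it is universally generated by $A^*(X)$. The map $A^*(X)\to A^*(Q)$ is also onto, since $A^*(Q)$ is generated by the Chern classes of $U_p/R$.

The following is a form of the Cayley trick.

\begin{lemma}\label{cayley}
Let $\xi$ be a family of nonzero subspaces of $\VV^\vee$ over a base $T\to BG$, and put $Y=\PP\xi\cap X^\vee$. Then $A_*(X^\circ_\xi)$ is generated over $A^*([X/G])$ by pullbacks from $T$ and by pushforwards from $Y\times_TX^\circ_\xi$ of classes $P\cdot\gamma$, where $\gamma\in A_*(Y)$ and $P$ is a polynomial in the $c_i(E)$.
\end{lemma}

\begin{proof}
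Let $\mathcal I=\{(w,p):w\in\PP\xi,\ p\in X_w^\circ\}$. It contains $\PP\xi\times_TX_\xi^\circ$ as a locally closed substack with normal bundle $(\xi/w)^\vee(1)$. The top Chern class of this bundle has degree $\pm1$ on the fibers of $\PP\xi$. By the self-intersection formula, restriction followed by pushforward maps $A_*(\mathcal I)$ onto $A_*(X^\circ_\xi)$. Now apply Lemma \ref{spread}(1) to $\mathcal I\to\PP\xi$, using the proper maps $\PP\xi\to\PP\xi$ and $Y\to\PP\xi$.
\end{proof}

For $C=X_\Xi$, put $W=\PP\Xi\cap X^\vee$. The tangency condition $\dim U_p\cap U_w=4$ is symmetric in $p$ and $w$. So $W$ is a transverse threefold section of $X^\vee$, and it contains no plane by the Lefschetz theorem. We also write $W\to U$ for the universal family and $\C=\C_U$. Products are taken over $U$, and $\int_x$ denotes pushforward along the factor $x$.

\begin{lemma}\label{W}
Let $n\ge4$ and $a+b<n$. Multiply any class on $W^a\times\C^b$ by a polynomial in tautological classes of $\C^{b+n}$ and classes pulled back from factors $W\times\C$. The pushforward of the product from $W^a\times\C^{b+n}$ to $\C^n$ is tautological.
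\end{lemma}

\begin{proof}
Exchange the roles of $X$ and $X^\vee$ in Lemma \ref{cayley}. For any $T\to U$, every class on $W\times T$ is then a sum of classes
\begin{equation}\label{transform}
\int_x\lambda(w,x)\,\tau(x,t),\qquad\lambda\in A^*(W\times\C),\quad\tau\in A_*(\C\times T).
\end{equation}
Pullbacks from $T$ take this form after inserting $\psi_x/12$.

We claim that $\int_w\prod_{i=1}^k\lambda_i(w,x_i)$ is tautological for all $\lambda_i\in A^*(W\times\C)$. This is clear for $k\le1$. By \eqref{transform} with $T=\C^2$, the product $\lambda_1(w,x_1)\lambda_2(w,x_2)$ is a sum of classes $\int_x\lambda(w,x)\tau(x,x_1,x_2)$. Here $\tau$ is tautological by the standing assumption, so the claim follows by induction on $k$.

Applying \eqref{transform} $a$ times writes a class on $W^a\times\C^b$ as a sum of classes
\[
\int_{x_1,\dots,x_a}\tau\prod_{i=1}^a\lambda_i(w_i,x_i),\qquad\tau\in A^*(\C^{a+b})=R^*(\C^{a+b}).
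\]
Now multiply by the given polynomial and integrate out each $w_i$ using the claim.
\end{proof}

\begin{prop}\label{g7}
For $g=7$ and $n=8,9$, the ring $A^*(U_n)$ is tautological.
\end{prop}

\begin{proof}
Since $C$ has no $g^1_4$, we have $h^0(K_C-D)\le1$, that is, $h^0(D)\le n-5$. By Lemmas \ref{ambient} and \ref{dual}, it suffices to treat $\mathcal X_j^n$ for $1\le j\le n-6\le3$.

For $\xi\in\mathcal G_j$, the set $Y=\PP\xi\cap X^\vee$ is cut out by quadrics and lies in $W$. So it consists of at most four points, or a line and at most one further point, or a smooth conic, or two lines. In each case we give classes that generate the ring $A^*(X^\circ_\xi)$ universally over $A^*(X)$.

\emph{Points.} By Lemma \ref{cayley}, an isolated point $w\in Y$ contributes the Chern classes of the corresponding bundle $E$.

\emph{A line.} Let $\ell\subset Y$ correspond to $R_3$, and let $p\in X_\xi^\circ$. Write $\overline U_p,\overline U_w$ for the induced isotropic planes in $R_3^\perp/R_3$. There is an exact sequence
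\[
0\to N=U_p\cap R_3\to E\to\overline U_p\cap\overline U_w\to0.
\]
As $w$ moves along $\ell$, the plane $\overline U_w$ runs through one ruling. The last term has constant dimension, so that dimension is $1$. Hence $N$ is a line bundle on $X_\xi^\circ$, and by Lemma \ref{cayley} the line contributes only the generator $c_1(N)$. On $C$, both $N^\vee$ and $(E/N)^\vee=\omega_C\otimes N$ are globally generated. One of them is therefore represented by an effective divisor of degree at most $6$.

\emph{A smooth conic.} The associated quadric $Q$ is a divisor in $X_\xi$. Its complement is an affine bundle over a smooth quadric threefold. By excision, the only generator needed is $[Q]$. The divisor $Q\cap C$ is a finite linear section of a quadric, so it has degree at most $2$.

\emph{Two lines.} Let $R_3,R_3'$ and $N,N'$ correspond to the lines, so that $R=R_3\cap R_3'$. At their common point $w$, the map $N\otimes N'\to\det E$ vanishes exactly where $R\subset U_p$, that is, along $Q$. So $c_1(N)$ and $[Q]$ suffice.

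Apply Lemma \ref{spread}(1) to $\mathcal X_j\to\mathcal G_j$. For the $T_\alpha$, take $\mathcal G_j$ itself and the reduced stacks of the following choices: four points of $Y$; a line and a point in $Y$; and, if $j=3$, a quadric $Q\subset X_\xi$, with or without a line in $Y$. These stacks are proper over $\mathcal G_j$, and the relevant bundles $E$, $N$, $\OO(Q)$ are defined over the whole of each of them.

Both $\mathcal F_j$ and $\mathcal X^n_j$ are smooth over $\mathcal G_j$. So $\pi_*\rho^*$ sends each resulting generator to the pushforward from $\C^n_T$, for some proper $T\to U$, of a cycle from $T$ times a polynomial in tautological classes and Chern classes of these bundles. After a proper surjective base change of $T$, we can choose and order the effective divisors above. By the seesaw theorem, $c_1(N)$ and $[Q]$ then become tautological in the new points, up to classes from $T$.

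We now have a proper map $T\to W^a\times\C^b$, where $(a,b)$ is at most $(4,0)$, $(1,6)$, $(0,2)$ or $(0,8)$. The last case requires $j=3$, hence $n=9$. So $a+b<n$ in all cases, and Lemma \ref{W} finishes the proof.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{eight}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
For $2g+n\ge24$ there is a non-tautological class by \cite[Theorem 1.1]{FT}. Let $2g+n\le23$. We use induction on $n$, starting from Proposition \ref{known}(1), and remove the following closed strata in order.

\emph{Step 1.} Remove the hyperelliptic and trigonal curves, by Proposition \ref{known}(2). For $g=6$, the type of smooth plane quintics is then admissible with $e=15$, and we remove these by Proposition \ref{planeprop}. No remaining curve has a $g^2_5$. Remove the bielliptic curves by Proposition \ref{biellprop}.

\emph{Step 2.} Every $g^2_6$ is now base point free and birational, and has only double points. So $(6;2,\dots,2)$ is admissible. Here $e=2g-2\ge n-1$ and $P$ is trivial, so Proposition \ref{planeprop} applies. Every curve of genus $6$ has a $g^2_6$, and that case is complete.

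\emph{Step 3.} Every $g^2_7$ is now base point free. It is birational because $7$ is prime, and its multiplicities are at most $3$. Remove the septics with $a$ triple points in order of decreasing $a$, so that each type is admissible at its turn. We have $e=2g-9+3a$. For $g=8,9$ this gives $n\le e$, as it does for $g=7$ and $a\ge2$. For $g=7$ and $a=1$, we have $n\le e+1$, and $P=H-E_1$ is base point free. For $g=7$ and $a=0$, Proposition \ref{planeprop} applies when $n\le7$, and then no curves remain. For $g=8$ the remaining curves have no $g^2_7$, and Proposition \ref{g8} completes the proof.

For $g=7$ and $n=8,9$, we stop before $a=0$. No remaining curve has a $g^1_4$. Indeed, if $A$ were one, the net $|K_C-A-x|$ of degree $7$ could not be very ample. By Riemann--Roch there would be a divisor $T$ of degree $3$ with $h^0(A+T)\ge3$, giving a septic with a triple point. So Proposition \ref{g7} completes genus $7$.

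\emph{Step 4.} Let $g=9$. Remove the remaining tetragonal curves by Proposition \ref{tetraprop}. Every $g^2_8$ is now base point free. It is either birational, with multiplicities at most $3$, or a double cover of a smooth quartic. In the latter case no fiber has degree $3$. So the octics with $a\ge1$ triple points are admissible in order of decreasing $a$. They have $e=3a$, and Proposition \ref{planeprop} applies for $n\le5$.

No remaining curve has a $g^1_5$. If $A$ were one, $|K_C-A|$ would be a $g^4_{11}$. Its virtual number of trisecant lines is $\binom93-9\cdot7=21\ne0$ \cite[Chapter VIII]{ACGH}. So there would be a divisor $T$ of degree $3$ with $h^0(A+T)\ge3$, giving an octic with a triple point. Proposition \ref{g9} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Every countable field of characteristic zero embeds in $\mathbb C$, and extension of scalars is injective on rational Chow groups. So the tautological classes generate $A^*(\M_{g,n})$ universally. As in the proof of Lemma \ref{spread}, the map $A_*(\M_{g,n})\otimes A_*(Y)\to A_*(\M_{g,n}\times Y)$ is then onto for all $Y$. By \cite[Lemma 4.3]{CLP}, this implies that the cycle class map surjects onto the pure cohomology.
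\end{proof}

\begin{proof}[Proof of Theorem \ref{eight}]
The class $[\mathcal B_8^4]$ is not tautological by \cite{vZ}. For finite generation we follow Steps 1--3. The strata of gonality at most $3$ and the plane strata contribute only tautological classes. Indeed, the one type with $n>e$ is $(7;2,\dots,2)$, where $n=e+1$ and $P=H$. The bielliptic locus contributes a finite-dimensional space, by Lemma \ref{ell} and Proposition \ref{known}(4).

On the Mukai locus, $h^0(D)\le3$. By Lemma \ref{dual}, it remains to show that $A^*(\mathcal X_j^8)$ is finite-dimensional in each degree for $j\le2$. The group $G$ has finitely many orbits on $G(j,\wedge^2V^\vee)$. For $j=2$ this follows from Kronecker's normal form, since a pencil of skew forms on $\mathbb C^6$ has at most three distinct eigenvalues. The rational equivariant Chow group for a stabilizer is a summand of the one for a maximal torus. The latter is generated over the Chow ring of the classifying stack by lifts of ordinary classes \cite{Br}. It is thus enough to show that each $A_*(X_\xi^8)$ is finite-dimensional.

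Having universally finitely spanned Chow groups is preserved by stratifications, open subsets, projective bundles, proper images and products. The variety $X_\xi$ is the image of the space of flags $\langle v\rangle\subset E$ with $E\in X_\xi$. This space is a projective bundle over each stratum of $\PP V$ on which the space of linear forms $\xi(v,-)$ has constant dimension. The stratum of dimension $0$ is linear. For $j=2$, the locus of dimension at most $1$ is the image of $\{(w,[v]):w(v,-)=0\}$, a stratified projective bundle over $\PP\xi=\PP^1$. Hence $X_\xi$ and its powers have the required property.
\end{proof}

\end{document}
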